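\documentclass[a4paper,envcountsame]{llncs}

\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\def \Z {\mathbb{Z}}
\def \R {\mathbb{R}}
\def \C {\mathbb{C}}
\def \u {{\vec{u}}}
\def \v {{\vec{v}}}
\def \w {{\vec{w}}}
\def \z {{\vec{z}}}
\def \t {{\vec{t}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ann}{Ann}
\newcommand{\gen}[1]{\langle #1 \rangle}
\newcommand{\row}[2]{#1^{[#2]}}

\title{A Linear Algebraic Approach to Nivat's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
Kari and Szabados proved that a non-periodic two-dimensional configuration has
more than $MN$ patterns of size $M\times N$, for all but finitely many pairs
$M,N$. We give a short, self-contained proof that uses linear algebra,
polynomials in one variable and one compactness argument. It needs neither the
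Nullstellensatz nor a periodic decomposition, and it treats all rectangles
alike. The proof is an induction on the number of cells in the window. It works
for every convex window and leaves no exceptional pairs, so it yields Nivat's
conjecture itself.
\end{abstract}

\section{Introduction}

Let $c\in A^{\Z^2}$ be a \emph{configuration}, that is, a coloring of the
square grid by a finite alphabet $A$. We move a finite window $D\subset\Z^2$
over $c$ and count the different views. The question is whether a small count
forces $c$ to repeat.

In precise terms, the \emph{$D$-pattern} of $c$ at position $\w\in\Z^2$ is the
map $\v\mapsto c_{\w+\v}$ on $D$. The \emph{complexity} $P_c(D)$ is the number
of different $D$-patterns of $c$, and it is written $P_c(M,N)$ when $D$ is an
$M\times N$ rectangle. A \emph{period} of $c$ is a non-zero $\v\in\Z^2$ with
$c_{\w+\v}=c_\w$ for all $\w$, and $c$ is \emph{periodic} if it has one. The
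count is considered small when
\begin{equation}\label{eq:low}
  P_c(D)\le |D|.
\end{equation}

\subsection*{Nivat's conjecture}

Morse and Hedlund \cite{MH38} showed that a bi-infinite word with at most $n$
factors of length $n$ is periodic. Nivat \cite{Niv97} proposed a planar
analogue.

\begin{conjecture}[Nivat]
A configuration satisfying \eqref{eq:low} for a rectangle $D$ is periodic.
\end{conjecture}

Periodicity was derived from $P_c(M,N)\le\alpha MN$ for $\alpha=1/144$ in
\cite{EKM03}, for $\alpha=1/16$ in \cite{QZ04} and for $\alpha=1/2$ in
\cite{CK15}. Rectangles with a side of length two, three and four are treated
in \cite{ST02}, \cite{CK16} and \cite{CG26}, respectively. The last of these
papers, from June 2026, lists as open both the conjecture and its extension to
convex windows. Some condition on the shape is needed, as a standard example
shows.

\begin{example}
Put $1$ in the cells $(2i,0)$ and $(1,2i+1)$ for $i\in\Z$, and $0$ elsewhere.
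This configuration is not periodic. Through $D=\{0,2,4\}^2$ one sees a single
row of ones, a single column of ones, or only zeros. Hence $P_c(D)=7<|D|$.\qed
\end{example}

\subsection*{The asymptotic version}

The main theorem of Kari and Szabados \cite{KS15,KS20} says that a non-periodic
configuration satisfies \eqref{eq:low} for only finitely many sizes of
rectangles. Their proof uses congruences modulo primes and the Nullstellensatz
to annihilate $c$ by a product of difference operators. It goes on to show that
the annihilator ideal is radical, decomposes the ideal, and counts patterns
separately in very thin, thin and fat rectangles. Sums of a horizontally and a
vertically periodic configuration need a further argument. Szabados
\cite{Sza18} later covered that case by proving the conjecture for all sums of
two periodic configurations, using the balanced sets of Cyr and Kra
\cite{CK15}.

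\subsection*{Our contributions}

We prove the theorem of Kari and Szabados from scratch, with an empty set of
exceptions (Corollary~\ref{cor:main}). Suppose that a non-periodic $c$
satisfies \eqref{eq:low} for a convex $D$. Two limits of translates of $c$
agree on a half-plane, and the annihilators of their difference are the
multiples of a single polynomial $\phi$ in one variable
(Lemma~\ref{lem:ideal}). A dimension count shows that $\phi c$ satisfies
\eqref{eq:low} for a smaller convex window (Lemma~\ref{lem:descent}), so $\phi
c$ is periodic by induction. This forces $c$ to be periodic too
(Lemma~\ref{lem:lift}).

Most ingredients have earlier sources, although we prove all of them here.
Annihilators and the elementary Lemmas~\ref{lem:ann} and~\ref{lem:1d} are from
\cite{KS15,KS20}. Lemma~\ref{lem:pair} is a case of a theorem of Boyle and Lind
\cite{BL97}, and Kari and Moutot \cite{KM23} already applied annihilators to
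differences of configurations that agree on a half-plane.
Lemmas~\ref{lem:strip} and~\ref{lem:lift} are a condensed form of the argument
of \cite{Sza18}, which builds on \cite{CK15}; see \cite{CG26} for convex
windows.

The author also recalls an unrefereed, machine-assisted proof of Nivat's
conjecture that circulated online in 2026, and an announcement of the convex
case, but cannot supply checked references or compare the texts. As recalled,
that proof lowers the complexity as in Lemma~\ref{lem:descent} and reduces by
induction to two periodic components. This strategy should be credited to it,
and no priority is claimed for Theorem~\ref{thm:convex}. As recalled, it also
still relies on the product of difference operators from \cite{KS15}.

The main simplification offered here is Lemma~\ref{lem:ideal}, which starts
from an \emph{arbitrary} non-zero annihilator. The product of difference
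operators, and the arithmetic and algebraic geometry behind it, are therefore
never needed. In addition, the last step works directly with $\phi c$ and one
minimal window, without splitting $c$ into components.

\section{Basic Concepts and Notation}

We take the symbols to be complex numbers. From now on a \emph{configuration}
is a map $\Z^2\to\C$ with finitely many values, and a \emph{sequence} is such a
map on $\Z$. Write $X^{(i,j)}=x^iy^j$. A Laurent polynomial $f=\sum a_\v X^\v$
has support $\supp(f)=\{\v\mid a_\v\ne0\}$ and acts on configurations by
\[
  (fc)_\w=\sum_\v a_\v\, c_{\w+\v}.
\]
This is multiplication of the formal series $\sum c_\w X^{-\w}$ by $f$. The
result is again a configuration, and the $X^\v c$ are the \emph{translates} of
$c$. The \emph{annihilators} of $c$ form the ideal
$\Ann(c)=\{f\in\C[x^{\pm1},y^{\pm1}]\mid fc=0\}$.

In the same way $\C[x^{\pm1}]$ acts on sequences. Row $k$ of $c$ is the
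sequence $\row{c}{k}=(c_{(i,k)})_{i\in\Z}$. For $f=\sum_j f_j(x)y^j$ we have
\begin{equation}\label{eq:rows}
  \row{(fc)}{k}=\sum_j f_j\,\row{c}{k+j}.
\end{equation}
Up to a monomial factor, a non-zero $g\in\C[x^{\pm1}]$ equals
$a_0+\dots+a_rx^r$ with $a_0a_r\ne0$. We call $r$ its \emph{width}. The
recurrence $gs=0$ can be solved in both directions, so two of its solutions
that agree in $r$ consecutive places are equal.

A finite set $D\subset\Z^2$ is \emph{convex} if it contains all lattice points
of its convex hull. The empty set is convex and has $P_c(\emptyset)=1$, so it
never satisfies \eqref{eq:low}. Convexity, complexity and periodicity do not
depend on the choice of a basis of $\Z^2$.

\begin{lemma}\label{lem:ann}
Let $c$ be a configuration or a sequence with $P_c(D)\le|D|$. Then $fc$ is
constant for some $f\ne0$ with $\supp(f)\subseteq D$.
\end{lemma}

\begin{proof}
The $D$-patterns are at most $|D|$ points $p\in\C^D$, so they lie on an affine
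hyperplane $\sum_{\v\in D}a_\v p_\v=a$. Take $f=\sum a_\v X^\v$.\qed
\end{proof}

\begin{lemma}\label{lem:1d}
Let $0\ne g\in\C[x^{\pm1}]$, let $s$ be a sequence and $c$ a configuration.
\begin{enumerate}[(a)]
\item If $gs$ is periodic, so is $s$. If $gc$ has a horizontal period, so does
      $c$.
\item If $g^2s=0$, then $gs=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) After multiplying $g$ by a suitable $x^p-1$ we may assume $gs=0$. Let $r$
be the width of $g$, and let $s$ take at most $q$ values. Two of
$s,xs,\dots,x^{q^r}s$ agree in the places $1,\dots,r$ and hence coincide. So
$s$ has a period between $1$ and $q^r$. For $c$, the same bound applies to all
rows, and they have the common period $(q^r)!$.

(b) By (a), some $x^p-1$ with $p\ge1$ annihilates $s$. Hence so does
$\gcd(g^2,x^p-1)$. This divisor has only simple roots, so it divides $g$.\qed
\end{proof}

Note that Lemmas~\ref{lem:ann} and~\ref{lem:1d}(a) together prove the
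Morse--Hedlund theorem: a sequence with at most $n$ factors of length $n$ is
periodic.

\section{Half-planes and the Annihilator Ideal}

A \emph{limit} of $c$ is a pointwise limit of translates of $c$. Since $c$ has
finitely many values, every pattern of a limit is a pattern of $c$, and every
sequence of translates has a convergent subsequence.

\begin{lemma}\label{lem:pair}
A non-periodic configuration $c$ has limits $e,e'$ that differ at the origin
and agree on a half-plane $\{\w\mid \w\cdot\t>0\}$, where $\t\in\R^2$ is a unit
vector.
\end{lemma}

\begin{proof}
There are infinitely many distinct translates of $c$, so for each $n$ two of
them agree on the disc $|\w|\le n$. Let $\w_n$ be a point of least norm where
these two differ; then $|\w_n|>n$. Applying $X^{\w_n}$ to both gives translates
$e_n,e'_n$ that differ at the origin and agree whenever $|\w+\w_n|<|\w_n|$.
With $\t_n=-\w_n/|\w_n|$, this condition reads
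\[
  \w\cdot\t_n>\frac{|\w|^2}{2|\w_n|}.
\]
Pass to a subsequence along which $e_n,e'_n,\t_n$ converge to $e,e',\t$. Each
$\w$ with $\w\cdot\t>0$ meets the condition for all large $n$.\qed
\end{proof}

The annihilator ideal of the difference $e-e'$ is very simple.

\begin{lemma}\label{lem:ideal}
Let $d$ be a configuration that is non-zero at the origin and vanishes on a
half-plane $\{\w\mid\w\cdot\t>0\}$, and suppose $\Ann(d)\ne\{0\}$. Then, in a
suitable basis of $\Z^2$, we have $\Ann(d)=\gen{\phi}$ with
\begin{equation}\label{eq:phi}
  \phi=a_0+a_1x+\dots+a_rx^r,\qquad a_0a_r\ne0,\quad r\ge1.
\end{equation}
\end{lemma}

\begin{proof}
Let $0\ne f\in\Ann(d)$. If $\v\cdot\t$ attained its minimum on $\supp(f)$ at
just one point $\v$, the sum defining $(fd)_{-\v}$ would have exactly one
non-zero term. So the minimum is attained twice, and $\t$ is orthogonal to a
non-zero integer vector. We may therefore choose the basis so that the
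half-plane is $\{(i,j)\mid j>0\}$.

Let $g=g_0(x)+g_1(x)y+\dots+g_n(x)y^n$ annihilate $d$. We claim that $g_0d=0$.
Otherwise $g_0d$, which vanishes on the half-plane, has a highest non-zero row,
say row $k$. Since $g(g_0d)=g_0(gd)=0$, formula \eqref{eq:rows} gives
\[
  0=\sum_{j\ge0} g_j\,\row{(g_0d)}{k+j}=g_0^2\,\row{d}{k}.
\]
By Lemma~\ref{lem:1d}(b) we get $g_0\row{d}{k}=0$, contrary to the choice of
$k$.

Now $(g-g_0)/y$ annihilates $d$ as well, and repeating the argument shows that
every $g_j$ does. Each annihilator has the form of $g$ up to a power of $y$.
Thus $\Ann(d)$ is generated by its intersection with the principal ideal domain
$\C[x^{\pm1}]$. A generator of that intersection is non-zero because $f\ne0$,
and it has positive width because $d\ne0$.\qed
\end{proof}

\section{Shrinking the Window}

Applying $\phi$ to a pattern shortens each of its rows. The next lemma shows
that at least one pattern is lost for each lost cell.

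\begin{lemma}\label{lem:descent}
Let $e,e'$ be limits of $c$ such that $\Ann(e-e')=\gen{\phi}$, with $\phi$ as
in \eqref{eq:phi}. Let $D$ be convex and put $D'=D\cap(D-(r,0))$. Then
\[
  P_c(D)-P_{\phi c}(D')\ \ge\ |D|-|D'|.
\]
\end{lemma}

\begin{proof}
Let $W\subseteq\C^D$ be spanned by the $D$-patterns of $e-e'$. We compute its
dimension and then bound it from above.

A polynomial supported in $D$ annihilates $e-e'$ exactly when its coefficient
vector is orthogonal to $W$ under the standard bilinear form. So these
annihilators form a space of dimension $|D|-\dim W$. By assumption they are the
products $\phi g$ supported in $D$. In each non-empty row of $\supp(g)$,
multiplication by $\phi$ keeps the leftmost point and moves the rightmost point
$r$ steps to the right. As the rows of $D$ are intervals,
$\supp(\phi g)\subseteq D$ is equivalent to $\supp(g)\subseteq D'$. Hence
\[
  \dim W=|D|-|D'|.
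\]

Define $\pi\colon\C^D\to\C^{D'}$ by $(\pi p)_\v=\sum_i a_i\,p_{\v+(i,0)}$. It
maps the $D$-patterns of $c$ onto the $D'$-patterns of $\phi c$, and so divides
the former into $P_{\phi c}(D')$ classes. Choose one member of each class and
subtract it from the other members of that class. This gives
$P_c(D)-P_{\phi c}(D')$ vectors, whose span contains the difference of any two
patterns from the same class. The $D$-patterns of $e$ and $e'$ at a common
position are patterns of $c$, and they lie in the same class because
$\phi e=\phi e'$. So the span contains $W$.\qed
\end{proof}

\section{Proving Nivat's Conjecture}

It remains to pass from periodicity of $\phi c$ to periodicity of $c$.

\subsection*{Configurations with a Periodic Multiple}

\begin{lemma}\label{lem:strip}
Let $c$ be non-periodic, and let $\phi c$ be periodic for some non-zero
$\phi\in\C[x^{\pm1}]$. Then for every $h\ge0$ there are two translates of $c$
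that agree on rows $1,\dots,h$ but not on row $0$.
\end{lemma}

\begin{proof}
Let $\v$ be a period of $\phi c$, let $r$ be the width of $\phi$, and let $c$
take $q$ values. The translates $X^{n\v}c$ with $0\le n\le q^{rh}$ are
distinct, and $\phi$ annihilates their differences. For each $k$, two of them
agree on the block $\{1,\dots,r\}\times\{k+1,\dots,k+h\}$, and therefore on the
whole of rows $k+1,\dots,k+h$. There are finitely many pairs, so one pair does
this for arbitrarily large $k$. Take such a $k$ so large that the pair differs
on some row $\ell\le k$, and take the largest such $\ell$. The pair agrees on
rows $\ell+1,\dots,\ell+h$. Now apply $y^\ell$ to both.\qed
\end{proof}

\begin{lemma}\label{lem:lift}
Let $P_c(D)\le|D|$ for a convex $D$, and let $\phi c$ be periodic for some
non-zero $\phi\in\C[x^{\pm1}]$. Then $c$ is periodic.
\end{lemma}

\begin{proof}
Suppose that $c$ is not periodic. By Lemma~\ref{lem:1d}(a), $\phi c$ has no
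horizontal period, so it has a period $(v_1,v_2)$ with $v_2\ne0$.

Replace $D$ by a minimal convex subset satisfying \eqref{eq:low}. Reflecting
$c$ and $D$ in the horizontal axis if necessary, we may assume that the bottom
row $E$ of $D$ has no more points than the top row. Translate $D$ so that these
rows have heights $0$ and $h\ge0$. Put $m=|E|$ and $B=D\setminus E$. The set
$B$ is convex, and so is $D\setminus\{\z\}$ for either endpoint $\z$ of $E$.
Minimality therefore has two consequences.
\begin{enumerate}[(i)]
\item We have $P_c(D)-P_c(B)\le|D|-(|B|+1)=m-1$. So at most $m-1$ of the
      $B$-patterns of $c$ extend to a $D$-pattern of $c$ in more than one way.
\item We have $P_c(D\setminus\{\z\})\ge|D|\ge P_c(D)$. So a $D$-pattern of $c$
      is determined by its restriction to $D\setminus\{\z\}$.
\end{enumerate}

\smallskip\noindent
{\bf A periodic strip.} By Lemma~\ref{lem:strip}, after translating $c$ we have
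a translate $c'$ that agrees with $c$ on rows $1,\dots,h$ but not on row $0$.
If $c$ and $c'$ agreed on some $E+(i,0)$, then by (ii) they would agree on
$E+(i\pm1,0)$, and inductively on all of row $0$. Hence they differ on every
$E+(i,0)$. Each $B$-pattern of $c$ at a position $(i,0)$ thus has at least two
extensions, and by (i) there are at most $m-1$ such patterns. In particular
$m\ge2$.

The top and bottom rows of $D$ both have at least $m$ points. At each height
$1,\dots,h$ the convex hull of $D$ therefore contains a horizontal segment of
length $m-1$, and $B$ contains $m-1$ consecutive points. So each of the rows
$1,\dots,h$ of $c$ has at most $m-1$ factors of length $m-1$, and is periodic
by the Morse--Hedlund theorem.

\smallskip\noindent
{\bf Extending the strip.} Take $f$ from Lemma~\ref{lem:ann}. After division by
a power of $y$ it has the form $f_0(x)+\dots+f_h(x)y^h$ with $f_0\ne0$, and
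$fc$ is constant. If rows $k+1,\dots,k+h$ of $c$ are periodic, then
$f_0\row{c}{k}$ is periodic by \eqref{eq:rows}, and $\row{c}{k}$ is periodic by
Lemma~\ref{lem:1d}(a). By downward induction, all rows of $c$ of height at most
$h$ are periodic.

In particular, the rows $-1,\dots,-|v_2|$ of $\phi c$ have a common period.
Every row of $\phi c$ is a shifted copy of one of these, so $\phi c$ has a
horizontal period. This is a contradiction.\qed
\end{proof}

\subsection*{The Main Result}

\begin{theorem}\label{thm:convex}
If a configuration $c$ satisfies $P_c(D)\le|D|$ for a convex set $D$, then $c$
is periodic.
\end{theorem}

\begin{proof}
We use induction on $|D|$, for all configurations simultaneously. For
$D=\emptyset$ the hypothesis never holds. Let $D\ne\emptyset$ and suppose that
$c$ is not periodic. Take $f$ from Lemma~\ref{lem:ann} and $e,e'$ from
Lemma~\ref{lem:pair}. Both $fe$ and $fe'$ equal the constant $fc$, so $f$
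annihilates $e-e'$. By Lemma~\ref{lem:ideal} we can change the basis of $\Z^2$
so that $\Ann(e-e')=\gen{\phi}$, with $\phi$ as in \eqref{eq:phi}.
Lemma~\ref{lem:descent} now gives
\[
  P_{\phi c}(D')\le P_c(D)-|D|+|D'|\le|D'|.
\]
The set $D'=D\cap(D-(r,0))$ is convex, and it is smaller than $D$ because
$r\ge1$. So $\phi c$ is periodic by the induction hypothesis. By
Lemma~\ref{lem:lift}, $c$ is periodic, a contradiction.\qed
\end{proof}

Rectangles are convex, so we obtain the main theorem of \cite{KS15} without
exceptional pairs.

\begin{corollary}\label{cor:main}
Every non-periodic two-dimensional configuration $c$ has $P_c(M,N)>MN$ for all
$M,N\ge1$. In particular, if $P_c(M,N)\le MN$ for infinitely many pairs $M,N$,
or even for one pair, then $c$ is periodic.
\end{corollary}

The definition of a configuration in \cite{KS15} also allows infinitely many
values. In that case every $P_c(M,N)$ is infinite, and the corollary holds
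trivially.

\end{document}
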